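\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\A{\mathbb{A}}
\newcommand\Ss{\mathbb{S}}
\newcommand{\ti}[1]{\widetilde{#1}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\artanh}{artanh}

\title{Integrable approximations for area-preserving homeomorphisms with zero entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Katok asked whether every low-dimensional conservative system with zero topological entropy is a limit of integrable systems. Bramham proved this, for uniform convergence, for smooth irrational pseudo-rotations of the disc. We prove it in the same sense for every area-preserving homeomorphism with zero entropy of a compact surface of genus zero. Such a map is a uniform limit of smooth diffeomorphisms, each of which preserves a Morse function and some area form. We first use the flux through a connexion to create periodic sets which are almost dense and have a simple braid type. We then build an integrable diffeomorphism from such a set.
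\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Goals and motivations}

\textbf{Main question}

The following is Problem 1 in Katok's list \cite{Kat}, as stated in \cite{Bra}.

\begin{question}\label{katok}
In low dimensions, is every conservative dynamical system with zero topological entropy a limit of integrable systems?
\end{question}

Throughout, $S$ is a compact connected oriented surface of genus zero, for instance the sphere, the disc or the annulus. It carries a smooth area $\mu$. All homeomorphisms of surfaces preserve the orientation.

\begin{definition}
A $C^\infty$ diffeomorphism of $S$ is \emph{integrable} if it preserves a smooth area form and a Morse function which is locally constant on $\partial S$.
\end{definition}

As in \cite{Bra}, limits are uniform and the invariant area form may depend on the approximating map.

\textbf{Pseudo-rotations}

An \emph{irrational pseudo-rotation} is an area-preserving homeomorphism which has exactly two periodic points once each boundary circle is collapsed to a point. The ergodic examples of Anosov and Katok \cite{AK} show that zero entropy is far from implying integrability.

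Using pseudoholomorphic curves, Bramham \cite{Bra} proved that every $C^\infty$ irrational pseudo-rotation of the disc is a uniform limit of diffeomorphisms of finite order. Le Calvez \cite{LC16} obtained this in class $C^1$, when the boundary map is $C^1$ conjugate to a rotation. Bramham and Zhang \cite{BZ} found area-preserving approximations for smooth pseudo-rotations of the annulus with generic rotation number. For homeomorphisms, an approximation was known in the opposite direction: the rotation is a limit of conjugates of the pseudo-rotation \cite{BCL}.

\textbf{General maps with zero entropy}

Franks and Handel \cite{FH}, and then Le Calvez and Tal \cite{LCT}, described maps of the sphere with zero entropy in terms of invariant annuli. Schr\"oder \cite{Sch} suggested combining this description with Bramham's theorem as a step towards Question \ref{katok}. Brandenbursky and Khanevsky \cite{BK} showed that a Hamiltonian diffeomorphism with zero entropy need not be a uniform limit of \emph{autonomous} ones. To our knowledge, no general approximation theorem on these surfaces went beyond pseudo-rotations.

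\textbf{Connexions and action functions}

Our constructions are related to the idea behind Joly's barcodes \cite{Jol}, which rests on Le Calvez's transverse foliations \cite{LC05}. Seen from an unlinked set of fixed points, a Hamiltonian homeomorphism looks like a Morse function. The gradient lines are replaced by \emph{connexions}, which are Brouwer lines joining fixed points, and the difference of action along a connexion is the area flowing through it.

Joly uses this picture to define invariants. We construct maps, in two steps: one uses the flux through a connexion, and the other resembles this picture. First, a small difference of action leaves no room for a large free disc, and this lets us enlarge an unlinked set until it is almost dense. Second, once a periodic set is almost dense, the remaining motion takes place across finitely many arcs. We show that these arcs admit an action function, and we use that function as a Hamiltonian.

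\subsection{Results}

\textbf{Theorems}

\begin{theorem}\label{main}
Every area-preserving homeomorphism of $S$ with zero topological entropy is a uniform limit of integrable diffeomorphisms.
\end{theorem}

\begin{coro}\label{iff}
An area-preserving $C^2$ diffeomorphism of $S$ has zero topological entropy if and only if it is a uniform limit of integrable diffeomorphisms.
\end{coro}

We also remove all differentiability from Bramham's theorem. No assumption on the entropy is needed here.

\begin{theorem}\label{pseudo}
Every irrational pseudo-rotation of the sphere, the closed disc or the closed annulus is a uniform limit of diffeomorphisms of finite order.
\end{theorem}

\textbf{First construction}

In section \ref{simplest} we consider an annulus without periodic points. By a small perturbation we create an almost dense periodic set whose mapping class has finite order.

\textbf{Second construction}

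In section \ref{construction} we show that a homeomorphism is close to an integrable diffeomorphism as soon as it has an almost dense periodic set whose mapping class has no pseudo-Anosov component.

\textbf{Third construction}

In section \ref{annuli} we show that, with zero entropy, a disc without periodic points either lies in an annulus without periodic points or crosses a periodic annulus of small area. In the second case we close one orbit by hand. The theorems are proved in section \ref{proofs}.

The following stronger forms of Question \ref{katok} are not settled here.

\begin{question}
Can the approximations be chosen to preserve $\mu$ itself? For smooth maps, can they be chosen to converge in a finer topology?
\end{question}

\section{Preliminaries}

We denote by $\widehat S$ the sphere obtained by collapsing each boundary circle of $S$. A connected open set is \emph{periodic} if it has finitely many iterates and any two of them are equal or disjoint. A set is \emph{free} if it is disjoint from its image. Recurrent means positively recurrent; a recurrent point is recurrent for every positive iterate.

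\subsection{Brouwer theory and rotation numbers}

A \emph{periodic free disc chain} is a cyclic sequence of free discs, pairwise equal or disjoint, in which some positive iterate of each disc meets the next one.

\begin{theorem}[Brouwer, Franks \cite{Fra}]\label{franks}
If a homeomorphism of the plane has a periodic free disc chain, in particular if it has a recurrent point which is not fixed, then some Jordan curve has index $1$.
\end{theorem}

In that case every homeomorphism which is close enough on compact sets has a fixed point.

Let $G$ be a homeomorphism of $\R/\Z\times\R$ isotopic to the identity, $\ti G$ a lift, and $T(x,y)=(x+1,y)$. Theorem \ref{franks} has the following consequence.

\begin{lem}\label{sign}
Suppose that $\ti G$ has no fixed point, and let $\ti\Delta$ be a free lift of a disc. Then the integers $m$ such that $\ti G^n(\ti\Delta)$ meets $T^m(\ti\Delta)$ for some $n\geq1$ are nonzero and all have the same sign.
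\end{lem}

Indeed, otherwise some translates of $\ti\Delta$ would form a periodic chain.

Consider a point $z$ whose forward orbit does not tend to an end. It has \emph{rotation number} $\rho(z)$ if the first coordinate of $(\ti G^n(\ti z)-\ti z)/n$ tends to $\rho(z)$ along every sequence of times $n\to+\infty$ at which $G^n(z)$ stays in a compact set.

\begin{theorem}[Poincar\'e--Birkhoff; see \cite{Fra,LC05,Wan}]\label{PB}
Suppose that every essential circle meets its image under $G$. If two recurrent points have rotation numbers $\rho_1<p/q<\rho_2$, then $\ti G^qT^{-p}$ has a fixed point.
\end{theorem}

The hypothesis on circles holds when $G$ preserves a finite measure of full support.

\begin{theorem}[Le Calvez--Tal {\cite[Theorem A]{LCT}}]\label{continuity}
Let $G$ be a homeomorphism of $\Ss^2$ with zero entropy and no wandering point, which fixes $a$ and $b$. In $\Ss^2\setminus\{a,b\}$, every point whose forward orbit does not tend to an end has a rotation number, and $\rho$ is continuous on the set of these points.
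\end{theorem}

\begin{theorem}[Le Calvez \cite{LC06}]\label{periods}
A homeomorphism of $\Ss^2$ other than the identity, with no wandering point and at least three fixed points, has periodic orbits of arbitrarily large period.
\end{theorem}

\subsection{Mapping classes}

We refer to \cite{FM} for the Nielsen--Thurston classification, Nielsen realization, the Alexander method and the minimal position of geodesics.

Let $Q\subset\Ss^2$ be a finite invariant set of $G$. We say that $G$ is \emph{tame relative to $Q$} if its mapping class has no pseudo-Anosov component. Equivalently, some power of this class is a \emph{multitwist}: a possibly empty product of nonzero powers of Dehn twists about disjoint, essential, non-peripheral and non-parallel curves. For a homeomorphism of $S$ we work in $\widehat S$, and the collapsed circles are always marked.

\begin{theorem}[see \cite{Han,Boy}]\label{pA}
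If $G$ is not tame relative to $Q$, then $G$ has positive entropy and periodic orbits of arbitrarily large period.
\end{theorem}

For four fixed points $a,b,x,y$, let $\ell(a,b;x,y)=\rho(x)-\rho(y)$, computed in $\Ss^2\setminus\{a,b\}$. This is the winding number of their cross-ratio along an isotopy from $\id$ to $G$. Hence $\ell(a,b;x,y)=\ell(x,y;a,b)$.

\begin{lem}\label{twist}
If $G$ is a nontrivial multitwist relative to $Q$, then for every $b\in Q$ there are $a,x,y\in Q$ with $\ell(a,b;x,y)\neq0$.
\end{lem}

\begin{proof}
Put $b$ at infinity and let $c$ be an innermost twisting curve. Take $a$ and $x$ inside $c$. Take $y\neq b$ outside $c$, but inside every other twisting curve which surrounds $c$. Up to sign, $\ell(a,b;x,y)$ is the exponent of the twist about $c$.
\end{proof}

\section{The simplest case: annuli without periodic points}\label{simplest}

In this section $A$ is an open annulus with a smooth finite area $\mu$. We consider an area-preserving homeomorphism $G$ of $A$, isotopic to the identity and without periodic points, and pairwise disjoint closed discs $\Delta_1,\dots,\Delta_s\subset A$.

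\begin{prop}\label{closeI}
There are a homeomorphism $k$ supported in $\bigcup\Delta_j$ and a finite $kG$-invariant set $P$ meeting every $\Delta_j$, such that the class of $kG$ relative to $P$ and the two ends has finite order.
\end{prop}

\subsection{The flux through a connexion}

Fix a lift $\ti G$. On the end compactification of $A$, the two ends are the only fixed points and they form a maximal unlinked set. A transverse foliation is then gradient-like \cite{LC05}, \cite[\S2.3]{Jol}. Any leaf $L$ is a connexion: it joins the two ends and its lifts are Brouwer lines of $\ti G$. The existence of such a line also follows from the theorem of Guillou and Sauzet, see \cite{Wan}.

Fix a lift $\ti L$. Put $e(\ti z)=j$ when $\ti z$ lies on $T^j\ti L$ or strictly between $T^j\ti L$ and $T^{j+1}\ti L$. The crossing number
$$\chi(z)=e(\ti G\ti z)-e(\ti z)$$
has constant sign, say $\chi\geq0$. The function $e$ differs from the first coordinate by a locally bounded function on $A$. So the Birkhoff average $\chi^*$ is almost everywhere the rotation number, a priori in $[0,+\infty]$.

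\begin{lem}
The function $\chi$ is integrable.
\end{lem}

\begin{proof}
Let $\Delta$ be a $G$-free disc. By recurrence, $\ti G^n\ti\Delta$ meets $T^m\ti\Delta$ for some $n\geq1$ and some $m$. Take an integer $j>m/n$. By Lemma \ref{sign}, all returns of $\ti\Delta$ under $T^{-j}\ti G$ are negative, so $\chi^*\leq j$ almost everywhere on $\Delta$. Thus $\chi^*$ is finite almost everywhere. By Theorem \ref{PB} it is almost everywhere equal to a constant $\alpha$. Since $\chi\geq0$, we get $\int\chi\,d\mu=\alpha\mu(A)$.
\end{proof}

By Dirichlet's theorem we can choose integers $p$ and $q\geq1$ such that
$$\Phi=(q\alpha-p)\mu(A)\quad\text{satisfies}\quad|\Phi|<\min_j\mu(\Delta_j).$$
The number $\Phi$ is the difference of action between the two ends for $\ti G^qT^{-p}$.

Let $\mathcal G$ be the group of area-preserving homeomorphisms supported in $\bigcup\Delta_j$, with the uniform topology. For $k\in\mathcal G$, let $\ti k$ be the lift which is the identity outside the lifted discs. We set
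$$G_k=kG,\qquad F_k=(\ti k\ti G)^qT^{-p}.$$
Let $X_k\subset A$ be the projection of the fixed point set of $F_k$, and let
$$\mathcal O=\{k\in\mathcal G\mid X_k=\emptyset\}.$$
The set $X_k$ is $G_k$-invariant. Each of its orbits meets the compact set $\bigcup\Delta_j$, because $G$ has no periodic point. Hence $\mathcal O$ is open, and it contains $\id$.

The next lemma adapts the estimate of free discs in \cite{AFLXZ}.

\begin{lem}\label{flux}
If $k\in\overline{\mathcal O}$, then $F_k(\inte\ti\Delta_j)$ meets $\inte\ti\Delta_j$ for every $j$.
\end{lem}

\begin{proof}
Otherwise there is a closed disc $\Delta\subset\inte\Delta_j$ with $\mu(\Delta)>|\Phi|$ whose lifts are $F_k$-free. This is an open condition on $k$, so we may assume that $k\in\mathcal O$.

On each lifted disc $e$ is bounded and $\ti k$ preserves the area. So $e\circ\ti k-e$ defines a bounded function on $A$ with integral zero. It follows that $\chi_k=e\circ F_k-e$ is integrable on $A$, with integral $\Phi$.

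Since $F_k$ has no fixed point, Theorem \ref{PB} shows that the Birkhoff average $\chi_k^*$ under $G_k^q$ is either nonnegative almost everywhere or nonpositive almost everywhere. By Lemma \ref{sign}, each return to $\Delta$ adds at least one turn, always in the same direction. Hence $|\chi_k^*|$ is at least the frequency of visits to $\Delta$. Integrating gives $|\Phi|\geq\mu(\Delta)$, a contradiction.
\end{proof}

\subsection{Enlarging the unlinked set}

We now close orbits, stopping at the first parameter for which one appears.

\begin{lem}\label{enlarge}
Suppose that $k\in\overline{\mathcal O}$ and $X_k\cap\Delta_j=\emptyset$. Then there is $k'\in\overline{\mathcal O}$ such that $X_{k'}$ contains $X_k$ and meets $\Delta_j$.
\end{lem}

\begin{proof}
By Lemma \ref{flux} there is $\ti z\in\inte\ti\Delta_j$ with $F_k(\ti z)\in\inte\ti\Delta_j$. Let $0=n_0<\dots<n_l=q$ be the times in $[0,q]$ at which the $G_k$-orbit of $z$ is in $\inte\Delta_j$. Let $\Delta\subset\inte\Delta_j$ be a closed disc containing the corresponding points in its interior. Choose distinct points $w_0,\dots,w_{l-1}$, with $w_i$ very close to $G_k^{n_i}(z)$, and put $w_l=w_0$.

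For $\kappa\in\mathcal G$ close to $k$, the first return of $w_i$ to $\Delta$ under $G_\kappa$ is
$$w_i^\kappa=G_\kappa^{n_{i+1}-n_i}(w_i)\in\inte\Delta.$$
These $l$ points are distinct, because first return maps are injective. If $\sigma\in\mathcal G$ is supported in $\Delta$ and sends each $w_i^\kappa$ to $w_{i+1}$, then $w_0\in X_{\sigma\kappa}$.

Choose such a map $\sigma$ for $\kappa=k$, together with a path $(\sigma_t)$ from $\id$ to $\sigma$ in $\mathcal G$, supported in $\Delta$. Let $k_n\in\mathcal O$ tend to $k$. For large $n$ we can extend $(\sigma_t)$ by a path supported in $\Delta$, of diameter tending to $0$, which ends at a map sending each $w_i^{k_n}$ to $w_{i+1}$. Composing with $k_n$ gives a path which starts in $\mathcal O$ and ends outside $\mathcal O$. Let $k_n'\in\overline{\mathcal O}$ be its first point outside $\mathcal O$.

The set $X_{k_n'}$ is nonempty. It meets $\Delta$, since otherwise it would be contained in $X_{k_n}=\emptyset$. A subsequence of $(k_n')$ converges to some $k'=\sigma_tk\in\overline{\mathcal O}$, and $X_{k'}$ meets $\Delta$ by compactness. Finally $X_k\subset X_{k'}$, because $X_k$ avoids $\Delta$.
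\end{proof}

\begin{lem}\label{unlinked}
If $k\in\overline{\mathcal O}$, then $F_k$ is isotopic to the identity relative to every finite set $Q\subset\R^2$ of its fixed points.
\end{lem}

\begin{proof}
The map $F_k$ is a limit of homeomorphisms without fixed points, so no Jordan curve has index $1$. By Theorem \ref{franks} all its periodic points are fixed. By Theorem \ref{pA} it is tame relative to $Q\cup\{\infty\}$.

Suppose that its class is not trivial. Pure mapping class groups of spheres have no torsion, so some power is a nontrivial multitwist. By Lemma \ref{twist} there is $a\in Q$ such that two fixed points have different rotation numbers in $\R^2\setminus\{a\}$. These numbers are integers. A free essential circle in this annulus would have index $1$, so Theorem \ref{PB} applies. It gives a periodic point whose rotation number is not an integer. This point is not fixed, a contradiction.
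\end{proof}

\begin{proof}[Proof of Proposition \ref{closeI}]
Starting from $\id$ and applying Lemma \ref{enlarge} at most $s$ times, we find $k\in\overline{\mathcal O}$ such that $X_k$ meets every $\Delta_j$. Let $P\subset X_k$ be a finite invariant set which also meets every $\Delta_j$. If $P$ is a single point, the mapping class group is finite and we are done.

Otherwise, take an essential simple closed curve through all the points of $P$. Let $\gamma$ be a lift of one of the arcs into which $P$ cuts it. Choose a large disc containing $\gamma\cup F_k(\gamma)$, and let $Q$ be the set of lifts of points of $P$ in this disc. By Lemma \ref{unlinked} the arcs $\gamma$ and $F_k(\gamma)$ are homotopic in $\R^2\setminus Q$, hence in the disc minus $Q$. So $G_k^q$ preserves each arc of the curve up to isotopy relative to $P$. The curve bounds two discs with one marked point each. By the Alexander method, the class of $G_k^q$ is trivial.
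\end{proof}

\section{Construction of the integrable diffeomorphisms}\label{construction}

This section uses neither an invariant measure nor the entropy. We identify $S$ with the complement of finitely many round open discs, with disjoint closures, in the round sphere. Distances and diameters refer to the round metric.

\begin{theorem}\label{realization}
There are $C,\delta_0>0$, depending only on $S$, with the following property. Let $F$ be a homeomorphism of $S$, and let $P\subset\inte S$ be a finite invariant set which is $\delta$-dense, with $\delta<\delta_0$. Suppose that $F$ is tame relative to $P$ and preserves a point of $P$ or a boundary circle. Let $\eta\geq\delta$ satisfy $\diam F(X)\leq\eta$ whenever $\diam X\leq10\delta$.

Then $F$ is within $C\eta$ of an integrable diffeomorphism. If the class of $F$ has finite order, then $F$ is within $C\eta$ of a diffeomorphism of finite order.
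\end{theorem}

The Nielsen--Thurston normal form is not sufficient for this. Near a long separatrix, for example, $F$ may be isotopic to the identity and still move points a definite distance. We will locate this defect in finitely many strips and correct it with a Hamiltonian flow.

\subsection{Hexagons and invariant curves}

After an arbitrarily small isotopy relative to $P$, the map $F$ permutes tiny round discs $D_p$ centred at the points $p\in P$. Let $N$ be the complement of their interiors in $S$. We call the circles $\partial D_p$ \emph{small}.

Consider the Voronoi graph of $N$, formed by the points with at least two nearest points on $\partial N$. For small $\delta$, each edge lies between two distinct boundary circles, at least one of which is small. From one interior point of each edge, draw the two shortest segments to $\partial N$. The resulting arcs cut $N$ into discs of diameter at most $10\delta$, one for each vertex. Add diagonals issued from small circles until every disc is bounded by exactly three arcs and three segments of $\partial N$. We obtain a system $\mathcal A$ of arcs which cuts $N$ into \emph{hexagons}. No arc has both endpoints on $\partial S$.

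Give $N$ the hyperbolic structure for which the hexagons are regular and right-angled. On the universal cover $\ti N$, let $\ti d(x,y)$ be the infimum of the round diameters of the projections of paths from $x$ to $y$. Fix a lift $\ti F$. A map $u$ homotopic to $F$ has a preferred lift $\ti u$. We write $u\approx F$ on a set if $\ti d(\ti u,\ti F)=O(\eta)$ above that set. All implied constants are universal.

The \emph{hull} of a compact connected set $X\subset\ti N$ is the union of the closed hexagons which meet $X$. The dual graph of the hexagons is a tree. So the hull is also the intersection of the closed half-planes containing $X$ which are bounded by lifted arcs disjoint from $X$. It is convex, and its $\ti d$-diameter exceeds that of $X$ by $O(\eta)$. Taking for $X$ a path, we get the following.

\begin{lem}\label{segment}
If $\ti d(x,y)=O(\eta)$, then the geodesic segment $[x,y]$ has $\ti d$-diameter $O(\eta)$.
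\end{lem}

Let $F^m$ be isotopic to a multitwist, and let $\mathcal C$ be the union of the geodesic twisting curves. It is invariant up to isotopy, since $F$ commutes with $F^m$.

\begin{lem}
There is a homeomorphism $F_1\approx F$ of $N$, isotopic to $F$, such that $F_1(\mathcal C)=\mathcal C$.
\end{lem}

\begin{proof}
Isotope $F$ to a map $F_1$ which sends every arc of $\mathcal A$ to a geodesic arc orthogonal to $\partial N$. The multicurves $F_1(\mathcal C)$ and $\mathcal C$ are isotopic, and both are in minimal position with $F_1(\mathcal A)$. So a further isotopy, preserving each arc of $F_1(\mathcal A)$, gives $F_1(\mathcal C)=\mathcal C$.

Let $\sigma$ be a lifted hexagon. If $\ti F(\sigma)$ lies on one side of a lifted arc of $\mathcal A$, then the three geodesic arcs bounding $\ti F_1(\sigma)$ lie in the same closed half-plane. So $\ti F_1(\sigma)$ lies in the hull of $\ti F(\sigma)$.
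\end{proof}

From now on we replace $F$ by $F_1$. Hexagons and their images still have diameter $O(\eta)$.

\subsection{The periodic model}

Let $M$ be the surface obtained by cutting $N$ along $\mathcal C$, and let $\ti M$ be $\ti N$ cut along the lifts of $\mathcal C$. The components of $M$ have negative Euler characteristic. The map $F$ acts on $M$, and $F^m$ is isotopic to the identity there. By Nielsen realization there are a hyperbolic surface $M_0$ with geodesic boundary, an isometry $r$ with $r^m=\id$, and a homeomorphism $h:M_0\to M$ such that
$$r_h=hrh^{-1}$$
is isotopic to $F$. We will adjust $h$ within its isotopy class.

\textbf{Strips.} The pieces of the arcs of $\mathcal A$ cut $M$ into hexagons and rectangles. Add a close parallel copy of each piece. We call the resulting regions \emph{cells}, and hulls in $\ti M$ are taken with respect to cells. A maximal chain of rectangles is a \emph{strip}. It has two \emph{sides} on $\partial M$ and two ends adjacent to hexagons. The strips correspond to the isotopy classes of our arcs.

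Let $\mathcal A_0$ be the set of geodesic arcs of $M_0$, orthogonal to the boundary, which represent these classes. For $a\in\mathcal A_0\cup r(\mathcal A_0)$, let $R(a)$ be the closed neighbourhood of $a$ of a fixed small width. We take the width so small that two lifted neighbourhoods meet only if their arcs cross or coincide.

On $R(a)$ we use coordinates $(s,t)$. Here $t$ is the arclength parameter of the projection to $a$, and $s\in[-1,1]$ is proportional to the hyperbolic sine of the signed distance to $a$. The hyperbolic area form is a constant multiple of $ds\wedge dt$.

Choose $h$ so that, for $a\in\mathcal A_0$, it maps $R(a)$ onto the corresponding strip, and so that the arcs in this strip are images of segments $\{s=\mathrm{const}\}$. We identify the strip with $R(a)$ and call all these segments \emph{rungs}. Each rung lies in a cell. We remain free to reparametrize $s$ on each strip.

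\begin{lem}\label{hexagons}
For every such $h$, we have $r_h\approx F$ on all hexagons of $M$, and on all strips $R(a)$ with $r(a)\notin\mathcal A_0$.
\end{lem}

\begin{proof}
We work in the covers. Let $\sigma$ be a hexagon, and let $e$ be a lifted arc disjoint from $\ti F(\sigma)$, with geodesic representative $a'$. In the model, $\sigma$ is a right-angled hexagon $\Sigma$ with the neighbourhoods of its three arcs removed. The arcs of $\ti r(\Sigma)$ represent those of $\ti F(\sigma)$. So $\ti r(\Sigma)$ lies on the corresponding side of $a'$.

Either $a'$ bounds $\ti r(\Sigma)$, and then its neighbourhood has been removed, or $R(a')$ is disjoint from $\ti r(\Sigma)$. In both cases $\ti r_h(\sigma)$ lies in the closed half-plane bounded by $e$ which contains $\ti F(\sigma)$. Hence it lies in the hull of $\ti F(\sigma)$.

Now suppose that $r(a)\notin\mathcal A_0$, and let $\sigma$ be a lifted rung of $R(a)$. With $e$ and $a'$ as before, the arc $\ti r(a)$ lies on the corresponding side of $a'$ and is different from $a'$. Their neighbourhoods are therefore disjoint. So the image of the whole strip lies in the hull of $\ti F(\sigma)$.
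\end{proof}

\begin{lem}\label{clip}
If $a$ and $r(a)$ belong to $\mathcal A_0$, there is an increasing homeomorphism $\kappa$ of $[-1,1]$ such that $(\kappa\times\id)\circ r_h\approx F$ on $R(a)$.
\end{lem}

\begin{proof}
Let $I$ be a lifted side. The segments $\ti F(I)$ and $I'=\ti r_h(I)$ lie on the same boundary line, with the same orientation. The endpoints of $I$ belong to hexagons. By Lemmas \ref{hexagons} and \ref{segment}, corresponding endpoints of $\ti F(I)$ and $I'$ bound segments of $\ti d$-diameter $O(\eta)$.

Compose $\ti F|_I$ with the nearest point projection onto $I'$. This gives a nondecreasing map $I\to I'$ which is $O(\eta)$-close to $\ti F$. The part of $I'$ which it misses lies in the two segments above. So there is an increasing homeomorphism $I\to I'$ which is $O(\eta)$-close to $\ti F$, and it defines $\kappa$. The estimate extends to the strip, since rungs and their images under $F$ have diameter $O(\eta)$.
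\end{proof}

We call $R(a)$ \emph{persistent} if the whole $r$-orbit of $a$ lies in $\mathcal A_0$. The other arcs form maximal chains $a,r(a),\dots,r^j(a)$ in $\mathcal A_0$. Along each chain, we reparametrize $h$ successively on $R(r(a)),\dots,R(r^j(a))$ so that Lemma \ref{clip} holds with $\kappa=\id$. By Lemma \ref{hexagons}, we then have
$$r_h\approx F\quad\text{outside the persistent strips.}$$
Let $u$ be the homeomorphism of $M$ which equals $(\kappa\times\id)\circ r_h$ on the persistent strips and $r_h$ elsewhere. Then $u\approx F$ on $M$.

\subsection{The drift along the persistent strips}

We orient $\partial M$ as the boundary of $M$, and attach a sign $\varepsilon$ to each of its circles.

Consider first a copy of a curve of $\mathcal C$. A lift is a line between two components $X$ and $X'$ of $\ti M$, where $X$ is on the side of our copy. On such lines, let $\ti u$ be the map induced from our side and $\ti u'$ the map induced from the other side. Both are $O(\eta)$-close to $\ti F$.

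On $X$ and $X'$, the map $\ti r_h^{\,m}$ coincides with deck transformations $\gamma_X$ and $\gamma_{X'}$. The element $\gamma_X^{-1}\gamma_{X'}$ translates the line by the exponent of the Dehn twist, which is not zero. Moreover $u=r_h$ on the invariant set outside the persistent strips. It follows that $\gamma_X^{-1}\ti u'^{\,m}$ has nonzero translation number on the line. We let $\varepsilon=\pm1$ be its sign. It depends only on the handedness of the twist. So it is the same for both copies of the curve, and it is invariant under $r_h$.

On a small circle we put $\varepsilon=1$, and we let $\ti u'$ be $\ti u$ followed by one positive full turn. This map is still $O(\eta)$-close to $\ti F$. On $\partial S$ we put $\varepsilon=0$.

\begin{lem}\label{time}
The sides $I\not\subset\partial S$ of the persistent strips carry increasing homeomorphisms $\tau_I:\inte I\to\R$ such that the maps $w:I\to r_h(I)$ defined by
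$$\tau_{r_h(I)}\circ w=\tau_I+\varepsilon(I)$$
satisfy $w\approx F$.
\end{lem}

\begin{proof}
We treat $\varepsilon=1$; for $\varepsilon=-1$, reverse the orientation. Let $j$ be the period of $I$, let $I_0$ be a lift, and put $I_i=\ti r_h^{\,i}(I_0)$. The isometry $r^j$ fixes $I$ pointwise, so it is the identity on that component. Hence $\ti r_h^{\,j}$ coincides with a deck transformation $\gamma$ on the component $X$ containing $I_0$. We use $\gamma$ to identify $I_j$ with $I_0$.

The maps $\ti u'$ and $\ti r_h$ satisfy the same equivariance relation. Therefore $(\gamma^{-1}\ti u'^{\,j})^{m/j}=\gamma_X^{-1}\ti u'^{\,m}$, and so $\gamma^{-1}\ti u'^{\,j}>\id$ on the whole line.

Let $u_i:I_i\to I_{i+1}$ be the restriction of $\ti u$. Put $U_i=u_{i-1}\cdots u_0$ and $V_i=u_{j-1}\cdots u_{i+1}$. Choose a homeomorphism $b$ of $I_0$ with $b>\id$ on the interior, and set
$$z_i=\max(u_i,V_i^{-1}bU_i^{-1}),\qquad w_i=\min\bigl(z_i,\max(u_i,\ti u')\bigr).$$
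The map $w_i$ is strictly increasing and $u_i\leq w_i\leq z_i$, so it is a homeomorphism $I_i\to I_{i+1}$. It lies between $\ti u$ and $\ti u'$. By Lemma \ref{segment} it is $O(\eta)$-close to $\ti F$.

Take $x_0\in\inte I_0$ and put $x_{i+1}=w_i(x_i)$. If $x_{i+1}=z_i(x_i)$ for some $i$, then $x_j\geq b(x_0)$, because $w\geq\ti u$ at all other steps. If not, then $x_{i+1}\geq\ti u'(x_i)$ for every $i$, and $x_j\geq\gamma^{-1}\ti u'^{\,j}(x_0)$. In both cases $x_j>x_0$.

Hence an increasing homeomorphism $\tau_{I_0}:\inte I_0\to\R$ conjugates $w_{j-1}\cdots w_0$ to the translation by $j$. We conclude by setting $\tau_{I_i}=\tau_{I_0}\circ(w_{i-1}\cdots w_0)^{-1}+i$.
\end{proof}

For a side contained in $\partial S$ we put $\tau_I=0$. Consider a persistent strip with sides $I^+$ and $I^-$, and let $s$ increase along $I^+$. The side $I^-$ has the opposite orientation, and at most one side lies in $\partial S$. So
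$$\xi=\tau_{I^+}-\tau_{I^-}$$
is an increasing homeomorphism from the set of interior rungs onto $\R$. We call
$$\nu=\varepsilon(I^+)-\varepsilon(I^-)$$
the \emph{drift} of the strip. Exchanging the two sides changes the signs of $s$, $\xi$ and $\nu$.

We reparametrize $h$ on every persistent strip so that $s=\tanh\xi$. This does not change $r_h$ elsewhere. Let $\psi$ be the homeomorphism of $M_0$ given by
$$\psi(s,t)=\bigl(\tanh(\artanh s+\nu),t\bigr)$$
on the persistent strips, and by the identity elsewhere.

\begin{lem}\label{drift}
We have $h\,r\psi\,h^{-1}\approx F$ on $M$.
\end{lem}

\begin{proof}
Take a rung of a persistent strip, with endpoints $x^\pm\in I^\pm$. The map increases $\tau_{I^+}-\tau_{I^-}$ by $\varepsilon(I^+)-\varepsilon(I^-)$. Both $\tau_{I^+}$ and $-\tau_{I^-}$ increase with $s$. So the image rung lies between the rungs through $w(x^+)$ and $w(x^-)$. If one side lies in $\partial S$, the image is the rung given by the other side. We conclude with Lemmas \ref{time} and \ref{segment}.
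\end{proof}

\subsection{An action function for the strips}

The rungs with $\nu\neq0$ are pushed to one side, like connexions. By the definition of $\nu$, the function $\varepsilon$ is an action function, in the sense of \cite[\S4]{Jol}, on the oriented graph which they define between the boundary circles. We extend it to a Hamiltonian.

Choose an $r$-invariant Morse function $H$ on $M_0$ with the following properties.
\begin{itemize}
\item It equals $\varepsilon$ on $\partial M_0$.
\item On each circle with $\varepsilon\neq0$, its outward derivative has the sign of $\varepsilon$.
\item Near each persistent strip with $\nu\neq0$, it is an affine function of $t$.
\end{itemize}
These conditions are compatible and $r$-invariant. To complete the definition, take $H$ quadratic at the isolated points where the stabilizer acts by nontrivial rotations, and extend it generically on the quotient. None of these points lies in a strip with $\nu\neq0$, since a rotation preserving a strip exchanges its sides.

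Let $\varphi^\lambda$ be the Hamiltonian flow of $H$ for the hyperbolic area. It commutes with $r$. We fix the sign convention so that it follows the boundary orientation where the outward derivative is positive. Near a strip with $\nu\neq0$ it reads $(s,t)\mapsto(s+c\nu\lambda,t)$, where $c>0$ depends only on the orbit of the strip.

\begin{lem}\label{squeeze}
There are homeomorphisms $K_\lambda$ of $M_0$, isotopic to the identity, such that $K_\lambda\,r\varphi^\lambda\,K_\lambda^{-1}$ converges uniformly to $r\psi$ as $\lambda\to0^+$.
\end{lem}

\begin{proof}
On the strips with $\nu\neq0$, put $K_\lambda=k_\lambda\times\id$, where $k_\lambda$ is an odd increasing homeomorphism of $[-1,1]$ such that
$$k_\lambda^{-1}(s)=c\lambda\artanh s\quad\text{for }|\artanh s|\leq\lambda^{-1/2}.$$
Use the same $k_\lambda$ along each orbit of strips, and put $K_\lambda=\id$ elsewhere. Then $K_\lambda$ commutes with $r$.

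On these strips, $K_\lambda\varphi^\lambda K_\lambda^{-1}=\psi$ wherever $|\artanh s|\leq\lambda^{-1/2}-2$. Near a strip, this map preserves $t$, is increasing in $s$, and sends the strip into an $O(\lambda)$-neighbourhood of itself. So it converges uniformly to $\psi$ there. Away from the strips it equals $\varphi^\lambda$, which tends to the identity.
\end{proof}

\subsection{Gluing the pieces}

\begin{proof}[Proof of Theorem \ref{realization}]
Fix a small $\lambda$, put $g_0=r\varphi^\lambda$, and identify $M_0$ with $M$ by $hK_\lambda$. By Lemmas \ref{drift} and \ref{squeeze}, we have $g_0\approx F$. The map $g_0$ preserves $H$ and the hyperbolic area.

The components of $M$ are the vertices of a tree, whose edges are the curves of $\mathcal C$. The map $F$ preserves a circle of $\partial N$, hence a vertex, which we take as the root. Near each boundary circle with $\varepsilon\neq0$, take action-angle coordinates $(y,\theta)$ for $H$, with $\theta\in\R/\Z$. Along $\mathcal C$ we orient them so that $y$ increases away from the root and the area form is $dy\wedge d\theta$. Between these collars, $g_0$ has the form
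\begin{equation}\label{twistform}
(y,\theta)\mapsto(y,\theta+\alpha(y)).
\end{equation}

Let $c$ be a curve of $\mathcal C$. Its two copies carry angle coordinates, which we lift to functions $\theta_0$ and $\theta_1$ on a line above $c$. The preferred lifts of the two boundary maps are translations, by $\alpha_0$ and $\alpha_1$, from these coordinates to the corresponding ones above $F(c)$. For $y\in[0,1]$ put
$$\theta_y=(1-y)\theta_0+y\theta_1,\qquad\alpha(y)=(1-y)\alpha_0+y\alpha_1.$$
Insert the annulus $[0,1]\times c$ between the two copies. Give it the coordinates $(y,\theta_y)$, and extend $g_0$ by formula (\ref{twistform}). By monotonicity, the $c$-coordinate of the image of $(y,x)$ lies between the two boundary images of $x$. By Lemma \ref{segment} it is within $O(\eta)$ of $F(x)$. Finally, cap each small circle with a disc and extend the map by rotations.

We obtain a smooth surface $S'$ with a smooth area form, and a homeomorphism $g$ of $S'$. After an arbitrarily small smoothing of the functions $\alpha$ near the gluing circles, $g$ is a smooth area-preserving diffeomorphism.

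To define a first integral, take $(-1)^nH+\mathrm{const}$ on each component at distance $n$ from the root. The sign $\varepsilon$ is the same on both copies of a curve, so the derivative in $y$ has the same sign at both ends of an inserted annulus. Starting from the root, we choose the constants and extend the function over each annulus as a function of $y$ without critical points. Over each disc we extend it radially, with one nondegenerate extremum. We make the same choices along each orbit. The result is a $g$-invariant Morse function, so $g$ is integrable.

Let $\pi:S'\to S$ collapse the inserted annuli onto $\mathcal C$ and send the discs onto the discs $D_p$. Then $\pi g$ is within $O(\eta)$ of $F\pi$. The map $\pi$ is a uniform limit of homeomorphisms, hence of diffeomorphisms. If $\pi'$ is a diffeomorphism close enough to $\pi$, then $\pi'g\pi'^{-1}$ is integrable and within $O(\eta)$ of $F$.

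If the class of $F$ has finite order, then $\mathcal C$ is empty. Every strip then has a side on a small circle, so it has diameter $O(\eta)$. Hence $r_h$ is within $O(\eta)$ of $u$, and so of $F$. We extend $r$ by rotations over the discs and conjugate as above.
\end{proof}

\section{The periodic annuli of a homeomorphism with zero entropy}\label{annuli}

In this section $f$ is an area-preserving homeomorphism of the sphere $\widehat S$ with zero entropy, and $B$ is an open disc without periodic points. We say that $B$ \emph{crosses} an open annulus if it meets both components of its complement.

\begin{prop}\label{dichotomy}
Let $E$ be an invariant set disjoint from $B$, with finitely many connected components. One of the following holds.
\begin{enumerate}
\item[(I)] The disc $B$ lies in a periodic annulus which is disjoint from $E$, has no periodic point, and whose return map fixes its ends.
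\item[(II)] The disc $B$ crosses periodic annuli disjoint from $E$, and the closure of the orbit of such an annulus can be taken of arbitrarily small area.
\end{enumerate}
\end{prop}

We prove it after the following lemma.

\begin{lem}\label{many}
Let $G$ be a homeomorphism of $\Ss^2$ of infinite order, with zero entropy and at least three periodic points, which preserves a finite measure of full support. Then there are $n\geq1$ and fixed points $a,b$ of $G^n$ such that $\A=\Ss^2\setminus\{a,b\}$ contains arbitrarily many pairwise disjoint essential open annuli which are $G$-periodic and $G^n$-invariant.
\end{lem}

\begin{proof}
By Theorem \ref{periods}, some iterate of $G$ has a finite invariant set containing three fixed points and a point which is not fixed. The corresponding class is not that of a rotation, so it has infinite order. It is tame by Theorem \ref{pA}. By Lemma \ref{twist} and Theorem \ref{PB}, some iterate $G^n$ has fixed points $a,b,x_1,x_2,x_3$ such that the $x_i$ have distinct rotation numbers in $\A$. Below, $\rho$ is the rotation number for a lift of $G^n$, and invariant means $G^n$-invariant.

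We will use the following observation twice.

$(*)$ \emph{Let $V\subset\A$ be open, connected and invariant, and suppose that $\rho$ takes values in a closed interval $J$ on its recurrent points. Let $Y$ be an invariant component of $\Ss^2\setminus V$ containing neither $a$ nor $b$. Then $\rho$ is constant on $Y$, equal to an integer of $J$.}

Indeed, $Y$ does not separate the sphere, so its lifts are compact and are permuted by the lift of $G^n$. Thus $\rho$ is a constant integer on $Y$. Recurrent points of $V$ accumulate on $\partial Y$, so this integer lies in $J$ by Theorem \ref{continuity}.

\emph{Step 1. We may assume that $\rho$ is not constant on some invariant continuum $K\subset\A$.}

Let $V_i$ be the union of the $G^n$-iterates of a small disc around $x_i$. By Theorem \ref{continuity}, we can arrange that $\rho$ takes values in pairwise disjoint closed intervals $J_i$ on the recurrent points of the $V_i$. Then the $V_i$ are pairwise disjoint. Two of them, say $V_1$ and $V_2$, are both essential in $\A$ or both inessential.

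Let $U_1$ be the complement of the component of $\Ss^2\setminus V_1$ which contains $V_2$, and define $U_2$ symmetrically. These are disjoint invariant open discs. So $K=\Ss^2\setminus(U_1\cup U_2)$ is an invariant continuum, and it meets $\overline{V_1}$ and $\overline{V_2}$.

In the essential case, each $U_i$ contains one of $a,b$. Then $K\subset\A$, and $\rho(K)$ meets both $J_1$ and $J_2$. In the inessential case, $(*)$ shows that $V_2$ lies in the component of $\Ss^2\setminus V_1$ containing $a$ and $b$, and conversely. Then $K$ contains $a,b$ and avoids $x_1,x_2$. Since $\ell(x_1,x_2;a,b)=\ell(a,b;x_1,x_2)\neq0$, it suffices to replace $(a,b)$ by $(x_1,x_2)$.

\emph{Step 2. Construction of the annuli.}

By continuity, $\rho(K)$ is a nontrivial interval. Let $\alpha\in\rho(K)$ be irrational. Let $J$ be a closed interval which has $\alpha$ in its interior and contains no integer. The compact invariant set $K\cap\rho^{-1}(\alpha)$ contains a recurrent point $z$.

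Consider the vector
$$R(x)=\bigl(\rho(G^jx)\bigr)_{j\in\Z/n\Z}.$$
It is continuous on the set of recurrent points outside the $G$-orbits of $a$ and $b$, and $R(Gx)$ is the cyclic shift of $R(x)$. Choose $\beta>0$ such that $[\alpha-\beta,\alpha+\beta]\subset J$ and distinct shifts of $R(z)$ are more than $2\beta$ apart in the supremum norm. Let $D$ be a disc around $z$, avoiding the orbits of $a$ and $b$, such that $|R-R(z)|<\beta$ on its recurrent points.

Let $\Omega$ be the component of $\bigcup_{j\in\Z}G^j(D)$ which contains $D$. It is $G$-periodic. If two iterates of $D$ meet, they share a recurrent point, so they correspond to the same shift of $R(z)$. Hence $\rho\in J$ on the recurrent points of $\Omega$.

The set $\Omega$ is essential. Otherwise it would lift injectively, and being periodic it would force $\rho(z)$ to be rational. It is also invariant. Otherwise $\Omega$ and $G^n(\Omega)$ would be disjoint and essential, and their complementary components containing $a$ would have different measures.

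By $(*)$, the only invariant components of $\Ss^2\setminus\Omega$ are the two which contain $a$ and $b$. Let $A_J$ be the complement of these two components. It is an essential invariant annulus. If $G^i(\Omega)=\Omega$, then $G^i(A_J)=A_J$. If not, each of $\Omega$ and $G^i(\Omega)$ lies in an invariant complementary component of the other, and so $G^i(A_J)\cap A_J=\emptyset$. Thus $A_J$ is $G$-periodic. For the same reason, disjoint intervals $J$ give disjoint annuli.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dichotomy}]
Let $W$ be the component of $\bigcup_{j\in\Z}f^j(B)$ which contains $B$. It is periodic, say of period $l$, and has no periodic point. By Moore's theorem, collapsing each component of its complement gives a sphere $\widehat W$. The map $G$ induced by $f^l$ on $\widehat W$ is a factor of $f^l$, so it has zero entropy. It preserves $\mu|_W$ and has infinite order, and $W=\bigcup_jG^j(B)$.

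The set $E$ and the sets $f^i(W)$, $0<i<l$, collapse to a finite invariant set $Z\subset\widehat W$. Consider a $G$-periodic annulus in $\widehat W\setminus Z$. Its preimage $A$ in $\widehat S$ is an open annulus disjoint from $E$. For $0<i<l$, the annulus $A$ lies in the component of $\widehat S\setminus f^i(W)$ containing $W$, and the annuli $f^{i+jl}(A)$ avoid that component. So $A$ is $f$-periodic.

The map $G$ has a fixed point by the Lefschetz theorem, and a second one by Theorem \ref{franks}. If it has no other periodic point, the complement of these two points gives case (I).

Otherwise we apply Lemma \ref{many}. At most $\#Z$ of the annuli meet $Z$, and we discard them. Each remaining annulus meets $W$, so its image under some $G^j$, $0\leq j<n$, meets $B$. Since $n$ is fixed, arbitrarily many annuli share the same $j$.

In this way we obtain in $\widehat S$ arbitrarily many pairwise disjoint periodic annuli, of period at most $ln$, which meet $B$ and avoid $E$. They all separate the same two continua, so they are linearly ordered. The disc $B$ crosses all of them except possibly the first and the last. Annuli which are not consecutive have disjoint closures. Hence one of the crossed annuli has a closure of arbitrarily small area, which gives case (II).
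\end{proof}

In case (II), one orbit can be closed directly.

\begin{lem}\label{closeII}
Let $A$ be a periodic annulus crossed by $B$, with return map $G$. There are a homeomorphism $k$, supported in a closed disc of $A\cap B$, and a periodic orbit $O$ of $kG$ meeting $B$, such that the class of $kG$ relative to $O$ and the ends of $A$ has finite order.
\end{lem}

\begin{proof}
There is a properly embedded line $c\subset A\cap B$ joining the two ends of $A$. The component of $A\cap B$ containing $c$ contains a recurrent point and one of its iterates. We move $c$ within this component so that it passes through both. So there is a smallest $n\geq1$ such that $G^n(c)$ meets $c$. The lines $c_i=G^i(c)$, $0\leq i<n$, are pairwise disjoint.

Take $z\in c$ with $G^n(z)\in c$. Choose $k$ sending $G^n(z)$ to $z$, supported in a disc around the subarc of $c$ between these points which avoids $c_1,\dots,c_{n-1}$. Then $O=\{z,\dots,G^{n-1}(z)\}$ is an orbit of $kG$. If $n=1$, the mapping class group is finite.

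If $n\geq2$, the map $kG$ sends $c_i$ to $c_{i+1}$ for $i<n-1$. It sends $c_{n-1}$ to a line through $z$ which avoids $c_1,\dots,c_{n-1}$. This line and $c_0$ lie in the same component of $A\setminus(c_1\cup\dots\cup c_{n-1})$, which is a disc containing no point of $O$ other than $z$. So their halves joining $z$ to a given end are isotopic. Thus $kG$ permutes, up to isotopy, the $2n$ halves of the lines $c_i$. These arcs cut the end compactification of $A$ into discs, and the class has finite order by the Alexander method.
\end{proof}

\section{Proofs of the approximation theorems}\label{proofs}

We first combine the two closing constructions.

\begin{prop}\label{closing}
Let $f$ be an area-preserving homeomorphism of $S$ with zero entropy, and let $\delta>0$. There are a homeomorphism $F$ within $\delta$ of $f$ and a finite $\delta$-dense $F$-invariant set $P\subset\inte S$, such that $F$ is tame relative to $P$ and preserves a point of $P$ or a boundary circle.
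\end{prop}

\begin{proof}
Choose finitely many open discs $B_i\subset\inte S$, of diameter less than $\delta$, such that any set meeting all of them is $\delta$-dense. We work in $\widehat S$. Let $P_0$ be a finite invariant set which contains the collapsed circles, a fixed point, and a periodic point in each $B_i$ that has one.

\emph{Choice of the annuli.} We treat the other discs one at a time, and build a finite invariant family of pairwise disjoint annuli avoiding $P_0$. Each orbit of annuli comes from case (I) or from case (II) of Proposition \ref{dichotomy}. We keep the total area of the closures of those of type (II) below $\min_i\mu(B_i)$.

If $B_i$ meets an annulus of type (I) already chosen, we do nothing. Otherwise $B_i$ contains a disc disjoint from all the annuli already chosen. We apply Proposition \ref{dichotomy} to this disc, with $E$ equal to the union of $P_0$ and of these annuli, and we add the orbit of the resulting annulus.

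\emph{The perturbation.} For each orbit of type (II), we apply Lemma \ref{closeII} to the crossed annulus. For each orbit of type (I), we choose one annulus $A$ in it, of period $l$. For each $B_i$ meeting some $f^j(A)$, $0\leq j<l$, we choose a closed disc of diameter less than $\delta$ in $A\cap f^{-j}(B_i)$, these discs being pairwise disjoint. We then apply Proposition \ref{closeI} to $f^l|_A$.

Let $k$ be the product of all these perturbations, and put $F=kf$. The supports lie in disjoint discs of diameter less than $\delta$, so $F$ is within $\delta$ of $f$. Let $Q$ be the union of $P_0$ and of the $F$-orbits that we have created. It meets every $B_i$ and contains a fixed point. We set $P=Q\cap\inte S$.

\emph{Tameness.} In each annulus $A$ of the family, choose a closed essential annulus $A'$ whose interior contains $Q\cap A$ and the part of the support of $k$ in $A$. The boundaries of the annuli $A'$ form a multicurve which is $F$-invariant up to isotopy relative to $Q$. It is enough to show that the return class on each complementary piece is tame. On the annuli $A'$ it has finite order, by construction.

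Let $Y$ be another piece, and let $Y^+$ be the union of $Y$ and of the annuli of the family which meet it. The set $Y^+$ is obtained from $Y$ by adding collars. These sets are permuted in the same way by $f$ and $F$, and $Q\cap Y=P_0\cap Y$. So the return class on $Y$ is the return class of $F$ on $Y^+$ relative to $P_0\cap Y$.

This is also the return class of $f$, because $k$ is isotopic to the identity inside the annuli. The return map of $f$ on the end compactification of $Y^+$ is a factor of an iterate of $f$. It has zero entropy, so it is tame by Theorem \ref{pA}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega_f$ be the modulus of continuity of $f$. The map $F$ given by Proposition \ref{closing} satisfies the hypotheses of Theorem \ref{realization} with $\eta=\omega_f(10\delta)+2\delta$. So $f$ is within $\delta+C\eta$ of an integrable diffeomorphism, and this bound tends to $0$ with $\delta$.
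\end{proof}

\begin{proof}[Proof of Theorem \ref{pseudo}]
One of the two periodic points in $\widehat S$ is fixed, hence both are. Apply Proposition \ref{closeI} to their complement, with discs of diameter less than $\delta$ chosen so that the resulting set is $\delta$-dense. Add to this set those of the two fixed points which lie in $\inte S$. The class of the perturbed map has finite order. We conclude as above, using the last assertion of Theorem \ref{realization}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{iff}]
One implication is Theorem \ref{main}. For the other, every ergodic measure of an integrable diffeomorphism is carried by a level set of a Morse function. This set is a finite graph, so integrable diffeomorphisms have zero entropy. A $C^2$ diffeomorphism with positive entropy has a horseshoe \cite{Kat80}. Its Markov crossings persist under small uniform perturbations, so all nearby homeomorphisms have positive entropy, and none of them is integrable.
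\end{proof}

\end{document}
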